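\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Sn}{(S^n\times S^n)}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Int}{Int}
\newcommand{\step}[1]{\par\vspace{2mm}\noindent\emph{#1}\par\vspace{1mm}}

\begin{document}

\title[Unfolding symplectic forms]{Unfolding symplectic forms:\\ existence up to the middle dimension}
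\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed, stably almost complex $2n$-manifold with a rational degree two class of positive volume receives an $n$-connected map of degree one from a closed symplectic manifold, pulling the class back to the symplectic class. In the simply connected case this realizes every such integral homotopy type, up to connected sum with an $(n-1)$-connected manifold. We also show that every compact almost complex manifold of dimension $2n\geq 6$ with nonempty boundary is diffeomorphic to a Liouville domain after connected sum with copies of $S^n\times S^n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a compact, connected and oriented manifold of dimension $2n$. When $M$ is closed we ask whether it is symplectic, and otherwise we ask whether it is a Liouville domain. This paper answers both questions up to a change of topology in degree $n$. For the first one we use the following language.

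\begin{definition}
A \textbf{stable formal symplectic structure} on a closed manifold $M$ is a stable almost complex structure together with a class $a\in H^2(M;\Q)$ such that $\langle a^n,[M]\rangle>0$.
\end{definition}

\begin{definition}
A map $f:X\to M$ of closed oriented $2n$-manifolds is a \textbf{middle equivalence} if
\begin{enumerate}
\item $f$ has degree one, and
\item $f$ is $n$-connected, i.e., bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.
\end{enumerate}
\end{definition}

The basic example is the collapse $M\#\Sn\to M$. For $n\geq2$ a middle equivalence preserves the fundamental group. By Poincar\'e duality it also preserves homology and cohomology, with arbitrary local coefficients, in every degree other than $n$.

\subsection{Context}

We first recall what is known about each question.

\subsubsection{Closed symplectic manifolds}

A closed symplectic manifold is almost complex and has a class $a$ with $a^n>0$. Taubes \cite{Tau94} found further obstructions in dimension $4$. A folklore conjecture says that there are none in higher dimensions; see \cite{Eli15}. Its homotopy theoretic form, which goes back to Thurston, asks which cohomology rings and homotopy types are realized by symplectic manifolds \cite{HT06,Mil20}.

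One way to weaken the problem is to keep $M$ and allow singularities. Cannas da Silva \cite{Can10} produced a folded symplectic form on every stably almost complex manifold. Baykur \cite{Bay06} in dimension $4$, and Breen \cite{Bre23} in general, upgraded this to folded Weinstein structures and folded Lefschetz fibrations. Eliashberg and Murphy \cite{EM23} constructed symplectic forms with a conical singularity whose link is overtwisted.

Another way is to insist on a symplectic form and change $M$. Gompf \cite{Gom95} realized all finitely presented groups as fundamental groups. Fine and Panov \cite{FP21} showed that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic manifold. Their construction does not control the degree, the fundamental group or the symplectic class.

\subsubsection{Liouville domains}

For $2n\geq 6$, an almost complex manifold built from handles of index at most $n$ is a Weinstein domain \cite{Eli90,CE12}. Liouville domains can have handles of higher index, and even disconnected boundary, as shown by the geometric examples of McDuff \cite{McD91}, Geiges \cite{Gei94}, and Massot, Niederkr\"uger and Wendl \cite{MNW13}. The $h$-principle of \cite{EM23} allows arbitrary topology, but it needs an overtwisted negative end, and such an end cannot be filled.

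\subsection{Main results}

Our first theorem says that formal data suffice outside the middle dimension.

\begin{theorem}\label{thm:closed}
Let $M$ be a closed connected manifold of dimension $2n\geq2$ with a stable formal symplectic structure with class $a$. Then there are a closed symplectic manifold $(X,\omega)$ and a middle equivalence $f:X\to M$ with $[\omega]=f^*a$.

Moreover, $TX$ is stably isomorphic as a complex bundle to $f^*(TM\oplus\zeta)$, where $\zeta$ is a virtual sum of powers of a line bundle whose Chern class is a multiple of $a$.
\end{theorem}

There is no hypothesis on $\pi_1(M)$. Because the degree is one, the theorem retains integral information: torsion, linking forms, Steenrod operations, and the values of cup products on the fundamental class.

\begin{corollary}\label{cor:sc}
If in addition $M$ is simply connected and $2n\geq6$, then there is a closed $(n-1)$-connected topological manifold $P$ such that $M\#P$ is homotopy equivalent to a closed symplectic manifold. For $2n=6$, $P$ is a connected sum of copies of $S^3\times S^3$.
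\end{corollary}

For Liouville domains the same method determines the diffeomorphism type.

\begin{theorem}\label{thm:liouville}
Let $W$ be a compact connected oriented manifold of dimension $2n\geq6$ with nonempty boundary. The following statements are equivalent:
\begin{enumerate}
\item $W$ admits an almost complex structure.
\item $W\#\,r\Sn$ admits a Liouville domain structure for all large $r$.
\end{enumerate}
\end{theorem}

Handles of every index up to $2n-1$ are allowed. For example, $W$ can be $S^{2n}$ minus any positive number of balls, or any closed stably almost complex manifold minus a ball. By doubling as in \cite{Bre23}, every almost complex $W$ is stably the positive region of a convex hypersurface.

\begin{remark}[What is not proved]
We do not remove the extra topology in degree $n$, so the folklore conjecture is not settled here. In Theorem \ref{thm:closed} we also have $p_1(X)=f^*(p_1(M)-c\,a^2)$ rationally, for some $c>0$. This is why the closed result concerns homotopy types and not diffeomorphism types.
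\end{remark}

Both proofs start from a form that is symplectic outside finitely many balls. Each ball is an achiral Lefschetz fibration over a disk, with one positive and one negative critical point, whose boundary monodromy is a commutator. We extend the central fibers of the balls to a global symplectic divisor, and replace the normal disks of that divisor by surfaces of positive genus. The base of each fibration now has genus, so the commutator is the boundary monodromy of a bundle without critical points. We substitute this bundle for the singular fibration. By letting the normal surfaces degenerate along a second divisor, we confine the new topology to degree $n$.

\begin{remark}[Sources of the ideas]
The singular forms come from \cite{EM23}, and the divisors from Donaldson's method \cite{Don96} in Mohsen's form \cite{Moh19}. Trading critical points for genus in the base is familiar in dimension $4$ \cite{EKKOS}. The degree one equivariant maps of Section \ref{subsec:thick} are those of Meyerhoff and Petrie \cite{MP76}, and the resulting operation is related to the knot products of \cite{KN77}. The last step in the proof of Theorem \ref{thm:liouville} follows the surgery method of Bowden, Crowley and Stipsicz \cite{BCS14}.
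\end{remark}

\subsection{Organization}

Section \ref{sec:prelim} lists the results we quote. Section \ref{sec:constr} constructs the model singularity, the divisors and the thickening operation. The main results are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Everything in this section is known.

\subsection{Normal maps}

Let $\tau$ be a stable vector bundle over a finite complex $K$. A \emph{normal map} is a map $f:X\to K$ from a compact manifold together with a stable isomorphism $TX\cong f^*\tau$. \emph{Normal bordisms} are defined in the same way. If $\tau$ is complex, then $X$ inherits a stable almost complex structure.

\begin{enumerate}
\item[(S1)] If $\dim X\geq 2j$, surgeries in the interior of $X$ make a normal map $j$-connected \cite[Theorem 1.2]{Wal99}.
\item[(S2)] If two $n$-connected normal maps from connected $2n$-manifolds $X_0,X_1$, $n\geq3$, are normally bordant rel boundary, then $X_0\#r_0\Sn\cong X_1\#r_1\Sn$ for some $r_0,r_1$ \cite[Theorem 2]{Kre99}.
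\item[(S3)] If $\Omega$ is a cobordism of dimension $2n\geq6$ and $(\Omega,\partial_+\Omega)$ is $(n-1)$-connected, then $\Omega$ is built on $\partial_-\Omega$ from handles of index at most $n$ \cite{Wal71}.
\end{enumerate}
We also use that a homotopy pushout of a $j$-connected map is $j$-connected.

\subsection{The defect}

Let $W^{2n}$ be compact, connected and stably almost complex, with the stable structure induced near $\partial W$ by an almost complex structure $J$. The homotopy fiber of $SO(2n)/U(n)\to SO/U$ is $(2n-2)$-connected and has $\pi_{2n-1}=\Z$. So there is a single obstruction to extending $J$ over $W$ within the given stable structure. We call it the \emph{defect} $d(W)\in\Z$. It is additive under gluing, and for closed $W$ we have
\begin{equation}\label{eq:defect}
2\,d(W)=\chi(W)-c_n[W];
\end{equation}
compare \cite{Sut65}. We give $S^n\times S^n$ the stable framing that bounds $S^n\times D^{n+1}$. Connected sum with it adds $(-1)^n$ to the defect and preserves normal bordism classes.

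\subsection{Overtwisted contact manifolds}

Every almost contact structure on a closed manifold is homotopic to a contact structure \cite{BEM15}. A contact structure supported by a negatively stabilized open book is overtwisted; this is classical in dimension $3$ and is part of \cite[Theorem 1.1]{CMP19} in higher dimensions.

\begin{theorem}[{\cite[Theorem 1.1]{EM23}}]\label{thm:EM}
Let $W$ be a connected almost symplectic cobordism of dimension $2n\geq4$ between nonempty contact manifolds. Suppose that a component of $\partial_-W$ is overtwisted, and if $n=2$ that a component of $\partial_+W$ is too. Then the almost symplectic structure is homotopic rel boundary to that of a Liouville cobordism between these contact manifolds.
\end{theorem}

\subsection{Quantitative transversality}

Let $L$ be a Hermitian line bundle with curvature $-2\pi i\omega$ over a symplectic manifold with a compatible almost complex structure. A sequence of sections $s_k$ of $L^k$ is \emph{asymptotically holomorphic} if
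\[
|\nabla^js_k|=O(k^{j/2})\quad(j\leq2),\qquad |\nabla^j\dbar s_k|=O(k^{j/2})\quad(j\leq1).
\]
It is \emph{uniformly transverse along} a submanifold $A$ if there is $\eta>0$ such that, for large $k$, $\nabla s_k|_{TA}$ has a right inverse of norm at most $(\eta\sqrt k)^{-1}$ at each point of $A$ where $|s_k|<\eta$.

\begin{theorem}[\cite{Don96,Aur97,Moh19}]\label{thm:DAM}
Given finitely many compact submanifolds, there is an asymptotically holomorphic sequence that is uniformly transverse along each of them.
\end{theorem}

Transversality along one submanifold is achieved by an arbitrarily small perturbation of any given sequence, so the submanifolds can be treated in turn. The perturbations are constructed locally. In particular, the ambient manifold may be open and $A$ may be a compact domain in it. We use transversality through the following consequence of the bound on $\nabla^2s_k$.

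\begin{enumerate}
\item[(T)] Let $\mathcal D$ be a smooth distribution near $A$ that contains a hyperplane of $TA$ at each point of $A$. There is no sequence of points at distance $o(k^{-1/2})$ from $A$ at which $s_k\to0$ and $\nabla s_k|_{\mathcal D}=o(\sqrt k)$.
\end{enumerate}

\section{Model singularities, divisors and thickenings}\label{sec:constr}

We say that a section of a complex line bundle \emph{cuts out} a codimension-$2$ symplectic submanifold if it vanishes transversally exactly there and induces the symplectic co-orientation.

\subsection{The model singularity}

Let $n\geq2$. Fix a cutoff function $\chi_0$ on $\C^n$, equal to $1$ near $0$ and supported in $\{|z|<\frac12\}$. For $b$ in a small ball $\mathcal B\subset\C^2$ about $0$, put
\[
G(z,b)=z_1^3+z_2^2+\dots+z_n^2+\chi_0(z)(b_1z_1+b_2),\qquad F_b=\{|z|\leq1,\ G(z,b)=0\}.
\]
Let $\mathcal B^*\subset\mathcal B$ be the set where $F_b$ is smooth. For $b\in\mathcal B^*$, $F_b$ is a symplectic submanifold of $\C^n$. It is the $A_2$ Milnor fiber, that is, the plumbing of the cotangent bundles of two Lagrangian $(n-1)$-spheres $S_1,S_2$. The group $\pi_1(\mathcal B^*)$ is the braid group on three strands, and its generators $\sigma_1,\sigma_2$ act by the Dehn twists $\tau_1,\tau_2$ about these spheres \cite[\S6]{KS02}.

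For a map $\beta:S\to\mathcal B$ from an oriented surface, define
\[
Z(\beta)=\{(p,z)\in S\times\C^n: z\in F_{\beta(p)}\}.
\]
For generic $\beta$ this is a transverse zero set, so
\begin{equation}\label{eq:frame}
TZ(\beta)\oplus\C\cong TS\oplus\C^n.
\end{equation}
The part where $|z|\geq\frac12$ is a product and does not depend on $\beta$. We record two properties.
\begin{enumerate}
\item[(Z1)] If $\beta=\beta'$ near $\partial S$, then $Z(\beta)$ and $Z(\beta')$ are bordant rel boundary, compatibly with \eqref{eq:frame}.
\item[(Z2)] If $\beta$ has values in $\mathcal B^*$ and rank at most $1$, then $G$ cuts out $Z(\beta)$ as a symplectic submanifold of $S\times\C^n$, for \emph{every} area form $\omega_S$ on $S$.
\end{enumerate}
For (Z1), take a generic homotopy in the ball $\mathcal B$. For (Z2), note that $Z(\beta)\to\C^n$ has rank less than $2n$. Hence $(\omega_S+\omega_{\C^n})^n=n\,\omega_S\wedge\omega_{\C^n}^{n-1}>0$ on $Z(\beta)$.

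The braid relation gives
\[
\sigma_2\sigma_1^{-1}=[\sigma_1\sigma_2,\sigma_1].
\]
Let $\D=\{|w|\leq R\}\subset\C$ with $R>1$, and let $\D'$ be obtained from $\D$ by replacing the unit disk with a one-holed torus. Choose two maps as follows.
\begin{itemize}
\item[$\diamond$] The map $\beta_1:\D'\to\mathcal B^*$ factors through a wedge of two circles representing $\sigma_1\sigma_2$ and $\sigma_1$, and depends only on $\arg w$ for $|w|\geq1$. It has rank at most $1$ and is surjective on $\pi_1$.
\item[$\diamond$] The map $\beta_0:\D\to\mathcal B$ equals $\beta_1$ for $|w|\geq1$ and is a constant in $\mathcal B^*$ for $|w|\leq\frac12$. It meets the discriminant transversally in two points, with monodromies $\sigma_2$ and $\sigma_1^{-1}$.
\end{itemize}
The \textbf{model ball} $B$ is $Z(\beta_0)\subset\C^{n+1}$ with its corners rounded. It is stably framed by \eqref{eq:frame}. Let $\lambda_B$ be the restriction of the radial Liouville form of $\C^{n+1}$, and let $F=\{w=0\}\subset B$. By (Z2), $d\lambda_B$ is symplectic near $\partial B\cup F$ and induces the given stable almost complex structure there. Near $F$, the pair $(B,\lambda_B)$ is the product of $F$ with a disk.

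\begin{lemma}\label{lem:model}
The manifold $B$ is a ball and $d(B)=(-1)^n$. For large $R$, the Liouville field of $\lambda_B$ points out of $\partial B$, and the contact structure on $\partial B$ is overtwisted.
\end{lemma}

\begin{proof}
We obtain $B$ from $F\times\D$ by attaching $n$-handles along $S_1$ and $S_2$ in different fibers. They cancel the two $(n-1)$-handles of $F$, so $B$ is a ball.

The Liouville field points out of the face $|z|=1$, where $B$ is a product. On the face $|w|=R$ the form $\lambda_{\C^n}+\frac12R^2\,d\arg w$ is a positive contact form for large $R$. The resulting contact manifold is that of the open book with page $F$ and monodromy $\tau_2\tau_1^{-1}$. This is a negative stabilization of $(T^*S_2,\tau_2)$, hence overtwisted.

Let $c:\D'\to\D$ collapse the handle inside $\{|w|<\frac12\}$. The manifold $Z(\beta_0\circ c)$ differs from $B$ in a region where both are products of $F$ with a surface, so the two have the same defect. By (Z2), $d(Z(\beta_1))=0$. Close up $Z(\beta_0\circ c)$ and $Z(\beta_1)$ with the same stably almost complex manifold. By (Z1) the results have the same number $c_n$, so \eqref{eq:defect} gives
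\[
2\,d(B)=\chi(Z(\beta_0\circ c))-\chi(Z(\beta_1))=2(-1)^n.\qedhere
\]
\end{proof}

\begin{definition}
A closed $2$-form $\omega$ on $M^{2n}$ is \textbf{symplectic with model singularities} if $\Int M$ contains disjoint copies of $B$ on which $\omega$ is a positive constant multiple of $d\lambda_B$, and $\omega$ is symplectic elsewhere.
\end{definition}

We absorb the constants into $\lambda_B$. Such a form determines a stable almost complex structure on $M$: glue the structure on the balls to that of $\omega$ outside them.

\begin{lemma}\label{lem:exist}
Let $W$ be a compact connected stably almost complex manifold of dimension $2n\geq4$. Suppose that $\partial W\neq\emptyset$ carries a positive contact structure $\xi$ compatible with the stable structure. Then some $W\#\,j\Sn$ has a $1$-form $\lambda$ such that $d\lambda$ is symplectic with model singularities and induces the stable structure, and $\lambda$ restricts to a positive contact form for $\xi$.
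\end{lemma}

\begin{proof}
First suppose that $n\geq3$ or that $\xi$ has an overtwisted component. Choose $j$ so that $m=(-1)^nd(W\#\,j\Sn)$ is positive, and embed $m$ disjoint copies of $B$. Their complement has defect zero by Lemma \ref{lem:model}. It is therefore an almost symplectic cobordism with overtwisted negative end, and Theorem \ref{thm:EM} makes it Liouville. After adding a piece of the symplectization at the negative end, we can glue the balls back with a small multiple of $\lambda_B$.

Now let $n=2$. Contact $(+1)$-surgery on a Legendrian unknot in $\partial W$ with $\mathrm{tb}=-3$ and $\mathrm{rot}=0$ gives an overtwisted manifold, because the knot is stabilized. The inverse surgery is a Weinstein cobordism $C$ from this manifold to $\partial W$ \cite{DGS04}. Smoothly, $C$ is the boundary sum of a collar of $\partial W$ with the disk bundle over $S^2$ of Euler number $2$, and $c_1$ vanishes on the sphere. So $C$ embeds in $W\#(S^2\times S^2)$, compatibly with the stable structures, as a neighborhood of $\partial W$, the diagonal sphere, and an arc between them. Apply the first case to the complement of $C$.
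\end{proof}

\subsection{Divisors with a prescribed part}

The next lemma extends the fibers $F$ to a global divisor. The idea is to add to a Donaldson section a term that grows exponentially toward the balls.

\begin{lemma}\label{lem:divisor}
Let $M$ be a compact $2m$-manifold with a Hermitian line bundle $L$ of curvature $-2\pi i\omega$. Let $U\subset\Int M$ be a compact domain such that $\omega$ is symplectic on $M\setminus\Int U$, and suppose that $\partial M$ is convex or empty. Suppose that near $U$ we are given
\begin{itemize}
\item[$\diamond$] a unit section $\e$ of $L$ with $\nabla\e=-2\pi i\lambda\,\e$, where the Liouville field of $\lambda$ points out of $U$, and
\item[$\diamond$] a complex function $w$ which is either identically $1$, or near $\partial U$ cuts out the Liouville cylinder over a Reeb invariant contact submanifold $\Gamma\subset\partial U$.
\end{itemize}
Then for all large $k$ there is a section $s$ of $L^k$ with the following properties.
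\begin{enumerate}
\item Near $U$ we have $s=w\,\e^k$.
\item On $M\setminus\Int U$, $s$ cuts out a symplectic submanifold, which meets $\partial M$ transversally in a positive contact submanifold.
\item If $w\equiv1$, the complement of a tubular neighborhood of $s^{-1}(0)$ is obtained from $U$ by attaching handles of index at most $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply $\omega$ and $\lambda$ by $2\pi$, so that $\nabla\e=-i\lambda\,\e$. Take a collar $[-3\delta,3\delta]_t\times Y$ outside $U$, with $\partial U=\{t=-3\delta\}$ and $\lambda=e^t\alpha$. We regard $Y$ and $\Gamma$ as lying in $\{t=0\}$. Put $\xi=\ker\alpha\cap\ker dt$ and $H=[-3\delta,3\delta]\times\Gamma$. Choose a compatible $J$ that preserves the contact structure of $\partial M$ and such that, on the collar, $J\partial_t$ is the Reeb field, $J\xi=\xi$, and $dw$ is complex linear along $H$.

With $\varphi=e^t-1$ we have $\lambda=-d\varphi\circ J$. Hence $\gamma=e^{-\varphi}\e$ satisfies $\nabla\gamma=-2\,\partial\varphi\,\gamma$, and
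\[
\nabla(w\gamma^k)=(dw-2kw\,\partial\varphi)\,\gamma^k.
\]
There is a constant $C$ such that for large $k$
\begin{equation}\label{eq:w}
|\dbar w|\leq C|w|,\qquad |dw-2kw\,\partial\varphi|\geq C^{-1}(1+k|w|).
\end{equation}
The first inequality holds because $\dbar w$ vanishes along $H$. For the second, evaluate on $\partial_t$, using $\partial_tw=O(|w|)$, and on $\xi=\ker\partial\varphi$, where $dw\neq0$ near $H$.

By Theorem \ref{thm:DAM}, choose $s_k$ uniformly transverse along $M\setminus\Int U$, $Y$, $\Gamma$ and $\partial M$. Define
\[
s=\chi_-s_k+\chi_+w\gamma^k.
\]
Here $\chi_-(t)$ rises from $0$ to $1$ on $[-2\delta,-\delta]$, $\chi_+(t)$ falls from $1$ to $0$ on $[\delta,2\delta]$, and both are locally constant elsewhere. Multiplying $s$ by a positive function will give (1) without changing the zero set.

\step{Step 1: There is no sequence $p_k\in M\setminus\Int U$ with $s(p_k)\to0$ and $\nabla s(p_k)=o(\sqrt k)$.}

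Suppose there is, and pass to subsequences as needed. If $p_k$ is outside the collar or $|\gamma^k(p_k)|\leq1/k$, the second term of $s$ tends to $0$ and has bounded derivative at $p_k$. This contradicts (T) for $M\setminus\Int U$.

Otherwise $\chi_+=1$ near $p_k$. Since $\nabla(\chi_-s_k)=O(\sqrt k)$, \eqref{eq:w} gives
\[
(1+k|w|)\,|\gamma^k|=O(\sqrt k)\quad\text{at }p_k.
\]
It follows that $t(p_k)=O(k^{-1}\log k)$ and $w\gamma^k\to0$. So $\chi_-=1$ near $p_k$, and $s_k(p_k)\to0$. If $|\gamma^k|=o(\sqrt k)$, then $\nabla s_k|_\xi=o(\sqrt k)$, which contradicts (T) for $Y$. If instead $|\gamma^k|/\sqrt k$ is bounded below, then $w(p_k)=O(1/k)$, so $p_k$ is at distance $o(k^{-1/2})$ from $\Gamma$. On $\xi\cap\ker dw$ we have $\nabla s_k=\nabla s=o(\sqrt k)$. This contradicts (T) for $\Gamma$.

\step{Step 2: The zero set.}

At a zero of $s$ the term $\chi_+w\gamma^k$ is bounded, so $\dbar s=O(1)$ by \eqref{eq:w}. By Step 1, $|\nabla s|\geq c\sqrt k$ there for some $c>0$. Thus $|\dbar s|<|\partial s|$, and $s$ cuts out a symplectic submanifold. Along $\partial M$ the same inequality holds on the contact hyperplanes, by (T). This proves (2).

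\step{Step 3: The complement.}

Let $w\equiv1$. Then $\dbar s=O(1)$ and $\nabla\dbar s=O(\sqrt k)$ everywhere. We follow the Morse theory argument of \cite{Don96} for $\psi=-\log|s|$, which equals $k\varphi$ near $\partial U$.

At a critical point of $\psi$ we have $|\partial s|=|\dbar s|=O(1)$, so $|s|$ is bounded below by Step 1. At a critical point of $\psi|_{\partial M}$ the same equality holds on the contact hyperplane, so $|s|$ is bounded below by (T). Write $\nabla s/s=-d\psi+i\theta$. Then $d\theta=-k\omega$ and $\theta-d\psi\circ J=2\operatorname{Im}(\dbar s/s)$. At both kinds of critical point we get
\[
-d(d\psi\circ J)=k\omega+O(\sqrt k),\qquad d\psi=O(\sqrt k).
\]
So the Hessian has positive trace on every complex line; in the boundary case, on every complex line in the contact hyperplane. In either case a subspace on which the Hessian is nonpositive has dimension at most $m$. After a small perturbation, $\psi$ and $\psi|_{\partial M}$ are Morse with all indices at most $m$. The sublevel sets of $\psi$ give (3).
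\end{proof}

\subsection{Thickening}\label{subsec:thick}

Let $q=2g+1\geq3$. Choose a smooth radial function $\kappa>0$ on $\C$ with $\kappa(v)\leq|v|^{-2g}$, and with equality for $|v|\geq\frac14$. Define
\[
\Phi_q:\C^2\to\C^2,\qquad \Phi_q(u,v)=\big(u^2-v^q,\ T(u,v)\big),\qquad T(u,v)=\kappa(v)\,u\bar v^{\,g}.
\]
This map is proper. It is $S^1$-equivariant for the weights $(q,2)$ on the source and $(2q,1)$ on the target. On the cusp $(u,v)=(t^q,t^2)$ we have $|T|\leq|t|$, and $T=t$ for $|t|\geq\frac12$. So for $|t|\geq1$ the value $(0,t)$ has exactly one preimage, near which $\Phi_q$ is biholomorphic. In particular, $\Phi_q$ has degree one.

For a Hermitian line bundle $L\to M$ and $k\geq1$ we get a fiberwise map
\[
\Phi_{k,q}:L^{qk}\oplus L^{2k}\longrightarrow L^{2qk}\oplus L^k.
\]
Let $\Phi:V\to V'$ be any finite product of such maps. Define the \textbf{thickening} $\Phi^*M\subset V$ to be the zero set of $\Phi-\Psi$, where $\Psi:V\to V'$ is a bounded fiber-preserving map for which this zero set is transverse. The projection $\Phi^*M\to M$ is a degree one normal map for the bundle $TM+V-V'$.

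Any two choices of $\Psi$ are homotopic through bounded maps, so the normal bordism class of $\Phi^*M$ is well defined. Transversality then gives the following, up to normal bordism.
\begin{enumerate}
\item[(P1)] Thickening preserves normal bordism over $M$, and $\Phi_2^*\Phi_1^*M=(\Phi_1\times\Phi_2)^*M$.
\item[(P2)] If $Q\subset M$ is a closed submanifold, its preimage in a generic $\Phi^*M$ is $\Phi^*Q$.
\item[(P3)] If $L$ is trivial, then $\Phi^*M\to M$ is the identity, as a normal map of pairs.
\end{enumerate}

Here is the symplectic model for this operation. Let $(D,\omega_D)$ be a compact symplectic manifold of dimension $2n-2$, and let $N\to D$ be a Hermitian line bundle with a unitary connection. Let $h$ be a section of $N^{2q}$ that cuts out a symplectic submanifold $\Delta$. Fix an $S^1$-invariant cutoff function $\chi_1$ on $\C^2$, equal to $1$ near $0$ and compactly supported in $\{|T|<1\}$. For small $\delta>0$ put
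\[
E=\big\{(x,u,v)\in N^q\oplus N^2:\ u^2-v^q=\delta\,\chi_1(u,v)\,h(x),\ \ |T(u,v)|\leq2\big\},
\]
with projection $\pi:E\to D$. We take $\delta$ so small that, away from $u=v=0$, the complex linear part of the vertical derivative of the equation is larger than its antilinear part. Then $E$ is a transverse zero set, and the critical set of $\pi$ is $\Delta\times\{0\}$.

Over $D\setminus\Delta$, $\pi$ is a bundle whose fiber is a surface of genus $g$ with one boundary component. Over $\Delta$ the fibers are cuspidal disks, which are contractible. The part of $E$ over a small tubular neighborhood of $\Delta$ retracts onto the part over $\Delta$, so $\pi$ is a homotopy equivalence there.

The map $T$ identifies $E\cap\{|T|\geq1\}$ with $\{1\leq|t|\leq2\}\subset N$. Let $\vartheta$ be the angular form of the connection on $N$, and let
\[
\nu=\tfrac12\operatorname{Im}(\bar u\,\nabla u+\bar v\,\nabla v),
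\]
a $1$-form on $N^q\oplus N^2$. On $E\cap\{|T|\geq1\}$ we have
\begin{equation}\label{eq:mu}
\nu=\mu(|t|)\,\vartheta,\qquad \mu(r)=\tfrac12\big(qr^{2q}+2r^4\big).
\end{equation}
We extend $\mu$ from $[1,2]$ to $[0,2]$ so that $\mu'>0$ for $r>0$ and $\mu=\frac12r^2$ near $0$.

\begin{lemma}\label{lem:tube}
For any positive function $\rho$ on $D$, the form $\pi^*\omega_D+\ve\,d(\rho\nu)$ is symplectic on $E$ for all small $\ve>0$.
\end{lemma}

\begin{proof}
This is the argument of Thurston and Gompf \cite{Gom04}. Near $\Delta$ the kernel of $\nabla h$ is symplectic and positively co-oriented. So there is a compatible $J_D$ for which $\nabla h$ is complex linear near $\Delta$. The connection defines $J=J_D\oplus i$ on $N^q\oplus N^2$. For small $\ve$ our form tames $J$ along the compact set $E$.

On a fixed neighborhood of $\Delta\times\{0\}$ the bundle $TE$ is $J$-invariant, hence symplectic. On the compact remainder, $\pi$ is a submersion whose fibers are symplectic for $d\nu$. There the top power of the form is $n\ve\rho\,\pi^*\omega_D^{n-1}\wedge d\nu+O(\ve^2)>0$.
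\end{proof}

\section{Proofs of main results}\label{sec:proofs}

Section \ref{subsec:unfold} removes model singularities. Section \ref{subsec:closed} proves Theorem \ref{thm:closed} by induction on dimension, and Section \ref{subsec:liouville} proves Theorem \ref{thm:liouville}.

\subsection{Unfolding}\label{subsec:unfold}

The following proposition is the main step in both proofs.

\begin{proposition}\label{prop:unfold}
Let $M$ be compact and connected of dimension $2n\geq4$, and let $\omega$ be symplectic with model singularities. Suppose that either
\begin{itemize}
\item[(a)] $M$ is closed and $[\omega]=c_1(L)$ for a line bundle $L$, or
\item[(b)] $\omega=d\lambda$, the Liouville field of $\lambda$ points out of $\partial M$, and $L$ is trivial.
\end{itemize}
Then there are $k,q$, a symplectic manifold $(X,\omega_X)$, and a normal map $f:(X,\partial X)\to(M,\partial M)$ with the following properties.
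\begin{enumerate}
\item The map $f$ is normally bordant to $\Phi_{k,q}^*M\to M$, and it induces the stable almost complex structure of $\omega_X$.
\item The form $\omega_X-f^*\omega$ is exact. In case (b), $X$ is a Liouville domain.
\item The map from the homotopy pushout $X\cup_{\partial X}\partial M$ to $M$ is $n$-connected. In case (a), this says that $f$ is $n$-connected.
\end{enumerate}
\end{proposition}

\begin{proof}
We do the same thing in every model ball, and write $B$ for any of them.

\step{Step 1: Choose two divisors.}

Give $L$ a connection of curvature $-2\pi i\omega$. As $B$ is simply connected, $L$ has a unit section $\e$ near $B$ with $\nabla\e=-2\pi i\lambda_B\,\e$ on $B$. Apply Lemma \ref{lem:divisor} with $U$ the union of the balls and $w$ the base coordinate. We get a section $s$ of $L^k$ cutting out a symplectic submanifold $D\subset M$ with $D\cap B=F$. Its normal bundle is $N=L^k|_D$.

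Apply the lemma again on $D$, with $U$ the union of the fibers $F$ and $w\equiv1$. For a large odd $q$ we get a section $h$ of $N^{2q}$ cutting out a symplectic submanifold $\Delta\subset D$, with $h=\e^{2qk}$ near $F$. Let $D^\circ$ be $D$ minus the interiors of the fibers $F$. Turning the handles of Lemma \ref{lem:divisor}(3) upside down gives:
\begin{equation}\label{eq:cells}
D^\circ\text{ is obtained from a neighborhood of }\Delta\cup\partial D\text{ by attaching cells of dimension}\geq n-1.
\end{equation}

Give $N$ a unitary connection for which $\e^k$ is parallel near $F$. By the symplectic neighborhood theorem, for small $\ve$ a neighborhood of $D$ is the tube
\begin{equation}\label{eq:tube}
\big(\{|t|\leq2\}\subset N,\ \ \pi^*\omega_D+\ve\,d(\mu(|t|)\,\vartheta)\big).
\end{equation}
We choose the identification to extend the product structure near $F$, so that there $t$ is a radial reparametrization of $w\,\e^k$.

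In case (b) we first normalize near the boundary. Write $D$ near $\partial M$ as the trace of an isotopy of contact submanifolds, and slow this isotopy to a stop in a thin collar. The symplectic volume form of the trace is affine in the speed and positive at speeds $0$ and $1$, so $D$ stays symplectic. Thus $D$ becomes a Liouville cylinder near $\partial M$. In the same way we make $h$ cylindrical near $\partial D$, and we take the connection to be cylindrical too. By the contact neighborhood theorem, after moving $\partial M$ along the Liouville flow, we can choose the tube so that it meets $\partial M$ in its part over $\partial D$, and so that $\lambda=\pi^*(\lambda|_D)+\ve\mu\vartheta$ near that part.

\step{Step 2: Thicken.}

Let $X_0$ be obtained from $M$ by replacing the tube with $(E,\pi^*\omega_D+\ve\,d\nu)$. By \eqref{eq:mu} and \eqref{eq:tube}, the forms agree on $\{1\leq|t|\leq2\}$. By Lemma \ref{lem:tube}, the new form is symplectic on $E$. Let $f_0:X_0\to M$ be $T$ on $E$ and the identity elsewhere.

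We claim that $f_0$ represents $\Phi_{k,q}^*M$. Deform $s$, keeping its zero set, so that $s=t$ on the tube, $|s|\geq2$ outside the tube, and $s/\e^k$ depends only on $w$ in $B$. Pull $h$ back to the tube and extend it over $M$. Consider the equations
\begin{equation}\label{eq:X0}
u^2-v^q=\delta\,\chi_1(u,v)\,h(x),\qquad T(u,v)=s(x),\qquad x\in M.
\end{equation}
Where $|s|\geq1$ they have the unique solution $(s^q,s^2)$. Over the tube, the second equation determines $t$ and the first defines $E$. So the solution set is $X_0$.

Next we compare stable almost complex structures. Where $|s|\geq1$, the vertical derivative of \eqref{eq:X0} is a complex isomorphism, so the induced structure is that of $M$. On the tube use $J_D\oplus i$, and deform the derivative of \eqref{eq:X0} linearly to its complex linear part. The deformation is constant where $|t|\geq1$. Throughout it, the second equation determines the normal component of a tangent vector. The first equation is unchanged near $\Delta\times\{0\}$, and elsewhere its vertical part keeps a dominant complex linear part. So the derivatives stay surjective. The proof of Lemma \ref{lem:tube} shows that their kernels stay symplectic for small $\ve$, and the final kernel is complex and tamed. Hence the induced structure on $E$ is that of the symplectic form.

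\step{Step 3: Remove the critical points.}

Over $B$ the right-hand sides of \eqref{eq:X0} depend on $x$ only through $w$. So
\[
f_0^{-1}(B)=Z(\beta_0\circ c)\subset\Sigma\times\C^n,
\]
where $\Sigma$ is $\D$ with a small central disk replaced by a surface of genus $g$, and $c:\Sigma\to\D$ is the projection. The $2$-form is the restriction of $d(\lambda_\Sigma+\lambda_{\C^n})$. Here $\lambda_\Sigma$ equals $\ve\nu$ on the new surface and the radial Liouville form elsewhere, and $d\lambda_\Sigma$ is an area form. The normal structure comes from \eqref{eq:frame} and the stable framing of $\Sigma$ given by \eqref{eq:X0}.

Since $g\geq1$, there is a $\pi_1$-surjective map $c':\Sigma\to\D'$ that is the identity on $\{|w|\geq1\}$. Put
\[
Z=Z(\beta_1\circ c')\subset\Sigma\times\C^n.
\]
Near its boundary, $Z$ coincides with $f_0^{-1}(B)$. By (Z2) it is symplectic everywhere. Let $X$ be obtained from $X_0$ by replacing each $f_0^{-1}(B)$ with $Z$. It is a symplectic manifold. Extend $f_0$ from a neighborhood of $\partial Z$ to a map of $Z$ into the ball $B$, and call the resulting map $f:X\to M$.

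By (Z1), $f$ is normally bordant to $f_0$. By (Z2) and Step 2, the induced stable almost complex structure is that of $\omega_X$. This proves (1).

\step{Step 4: The symplectic class and the boundary.}

Define a $1$-form $\theta$ on $X$ as $\ve\nu-f^*(\ve\mu\vartheta)$ on $\pi^{-1}(D^\circ)\subset E$, as $\lambda_\Sigma+\lambda_{\C^n}-f^*\lambda_B$ on $Z$, and as zero elsewhere. These definitions agree near the interfaces, and $d\theta=\omega_X-f^*\omega$.

In case (b), the primitive $f^*\lambda+\theta$ restricts on $\partial X$ to the old contact form outside $E$, and to $\alpha_E=\pi^*(\lambda|_{\partial D})+\ve\nu$ on $\pi^{-1}(\partial D)$. Apply Lemma \ref{lem:tube} with a function $\rho$ that is the exponential of the Liouville coordinate near $\partial D$. It shows that $d(\rho\,\alpha_E)$ is symplectic on a cylinder over $\pi^{-1}(\partial D)$ for small $\ve$. So $\alpha_E$ is a positive contact form. This proves (2).

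\step{Step 5: Connectivity.}

All collapses below are homotopy pushouts. Let $E^\circ$ be $\pi^{-1}(D^\circ)$ with the fibers over $\partial D$ collapsed to points. The map $E^\circ\to D^\circ$ is a homotopy equivalence over a neighborhood of $\Delta\cup\partial D$. Over a $j$-cell of \eqref{eq:cells} it is a product whose fiber is homotopy equivalent to a wedge of circles. Such a cell contributes only relative cells of dimension $j+2\geq n+1$ to the mapping cylinder. So $E^\circ\to D^\circ$ is $n$-connected.

Let $\bar X$ be obtained from $X\cup_{\partial X}\partial M$ by collapsing all fibers over $D^\circ$. By the last paragraph, the map to $\bar X$ is $n$-connected. Let $\bar M\simeq M$ be obtained by collapsing the normal disks over $D^\circ$. The induced map $\bar X\to\bar M$ is the identity outside the balls. Over each ball it is a map from the image $\bar Z$ of $Z$ to a contractible space, and it is the identity on the boundary. It therefore suffices to show that $\bar Z$ is $(n-1)$-connected.

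Now $Z$ is an $F$-bundle over $\Sigma$, trivial along $\partial F$. Up to homotopy, $\bar Z$ is obtained from $Z$ by collapsing $\partial F\times\Sigma$ to $\partial F$. The pair $(F,\partial F)$ has cells of dimension at least $n-1$, so $\bar Z$ is obtained from $F\simeq S_1\vee S_2$ by attaching cells of dimension at least $n$. Thus $\bar Z$ is $(n-2)$-connected, and $\pi_{n-1}(F)\to\pi_{n-1}(\bar Z)$ is onto. With a base point on $\partial F$, this homomorphism is invariant under the monodromy group, which contains $\tau_1$ and $\tau_2$. By the Picard--Lefschetz formula, $\tau_1[S_2]=[S_2]\pm[S_1]$ and $\tau_2[S_1]=[S_1]\pm[S_2]$; for $n=2$ these are read as products in the free group $\pi_1(F)$. So both generators die in $\bar Z$. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:closed}}\label{subsec:closed}

After rescaling we may assume that $a=c_1(L)$. We prove the following stronger statement by induction on $n$.

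\begin{proposition}
Let $M^{2n}$ be closed, connected and stably almost complex, and let $L$ be a line bundle with $c_1(L)^n>0$. For some product $\Phi$ of maps $\Phi_{k,q}$, the thickening $\Phi^*M\to M$ is normally bordant to an $n$-connected normal map $f:X\to M$ such that $X$ has a symplectic form in the class $f^*c_1(L)$ inducing its stable almost complex structure.
\end{proposition}

\begin{proof}
Let $n=1$, and let $\ell>0$ be the degree of $L$. As in \eqref{eq:X0}, $\Phi_{1,q}^*M$ is $M$ with $\ell$ disks replaced by stably framed surfaces with one boundary component. Its Chern number is $c_1[M]-(q-1)\ell$. Framed surgery reduces the genus of each inserted surface to at most one, and we may also add trivial handles. So every even integer at most $\chi(M)-2\ell$ is the Euler characteristic of a $1$-connected representative. For large $q$ we choose one whose Euler characteristic equals its Chern number. It has defect zero, and we give it an area form of total area $\ell$.

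Now let $n\geq2$.

\step{Step 1: Make a divisor symplectic.}

Let $Q_0\subset M$ be the zero set of a generic section of $L$. The inclusion is a normal map for $TM-L$. By (S1), it is normally bordant to an $(n-1)$-connected map $Q_1\to M$. The manifold $Q_1$ is connected, and $\langle c_1(L)^{n-1},[Q_1]\rangle>0$. The induction hypothesis and (P1) give a product $\Phi_1$ and an $(n-1)$-connected normal map $Q\to M$, normally bordant to $\Phi_1^*Q_0$. The manifold $Q$ has a symplectic form $\omega_Q$ in the class $c_1(L)$, inducing its stable almost complex structure.

\step{Step 2: Build a manifold around it.}

Let $S\to M$ be the circle bundle of $L$. By (P2), $M_1=\Phi_1^*M$ contains $\Phi_1^*Q_0$ as the zero set of a section of $L$. Take the disk bundle of $L$ over a normal bordism from $\Phi_1^*Q_0$ to $Q$, and attach it to $M_1\times[0,1]$ along a tubular neighborhood of $\Phi_1^*Q_0\times\{1\}$. This is a normal bordism from $M_1$ to a manifold
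\[
M_2=N_Q\cup W,
\]
where $N_Q$ is the disk bundle of $L$ over $Q$. The map $W\to M$ lifts to $S$, extending the tautological lift on $\partial W=Q\times_MS$. By (S1) we may assume that $W\to S$ is $n$-connected. In particular, $W$ is connected.

Then $M_2\to M$ is $n$-connected. Indeed, it factors as
\[
N_Q\cup_{\partial W}W\longrightarrow N_Q\cup_{\partial W}S\longrightarrow M.
\]
The first map is a pushout of $W\to S$. The second is the fiberwise join of $Q\to M$ and $S\to M$. Its homotopy fiber is the double suspension of that of $Q\to M$, and so is $n$-connected.

\step{Step 3: Construct a singular form and unfold it.}

Let $\vartheta$ be the angular form of a connection on $L|_Q$ with $d\vartheta=-2\pi\omega_Q$. Write $N_Q=\{r\leq\frac12\}$, and put $\lambda=\frac1{2\pi}(r^2-1)\vartheta$ on $N_Q\setminus Q$. Then $d\lambda$ extends to a symplectic form on $N_Q$ that induces the given stable structure $TQ\oplus L$. The Liouville field points into $N_Q$, so $\lambda$ is a positive contact form on $\partial W$.

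Apply Lemma \ref{lem:exist} to $W$. The added copies of $S^n\times S^n$ change neither the normal bordism class of $M_2$ nor the connectivity of its map to $M$. After attaching a piece of the symplectization and rescaling, the resulting $1$-form on $W$ extends $\lambda$. We obtain a form $\omega$ on $M_2$ that is symplectic with model singularities. Its primitive on $M_2\setminus Q$ has singular part $-\vartheta/2\pi$ along $Q$. So $[\omega]$ is Poincar\'e dual to $Q$, that is, $[\omega]=c_1(L)$.

Proposition \ref{prop:unfold}(a) now gives a symplectic manifold $X$ and an $n$-connected map $X\to M_2$ representing $\Phi_{k,q}^*M_2$. By (P1), the composite $X\to M$ represents $(\Phi_1\times\Phi_{k,q})^*M$. It has all the required properties.
\end{proof}

Theorem \ref{thm:closed} follows, with $\zeta=V-V'$.

\begin{proof}[Proof of Corollary \ref{cor:sc}]
The kernel of $H_n(X)\to H_n(M)$ is a free group with unimodular intersection form. By the relative Hurewicz theorem, it has a basis of spheres that are null-homotopic in $M$. By Wall's embedding theorem \cite{Wal66}, the wedge of these spheres is homotopy equivalent to a codimension-$0$ submanifold $P_0\subset X$ with simply connected boundary. Unimodularity makes $\partial P_0$ a homotopy sphere. Hence $X$ is homeomorphic to $M'\#P$, where $M'=X/P_0$ and $P=P_0/\partial P_0$.

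Since $f|_{P_0}$ is null-homotopic, $f$ factors up to homotopy through a map $M'\to M$. This is a homology isomorphism of simply connected manifolds, so it is a homotopy equivalence and $X\simeq M\#P$. For $n=3$, $P$ is a smooth $2$-connected $6$-manifold, hence a connected sum of copies of $S^3\times S^3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:liouville}}\label{subsec:liouville}

In the exact case $L$ is trivial, so thickening does not change the stable tangent bundle. This is why we can control the diffeomorphism type.

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Since $W$ embeds in $W\#\,r\Sn$, (2) implies (1).

Conversely, let $W$ be almost complex. By \cite{BEM15}, $\partial W$ has a compatible contact structure. By Lemma \ref{lem:exist}, after replacing $W$ with some $W\#\,j\Sn$, we are in case (b) of Proposition \ref{prop:unfold}. We get a Liouville domain $X$ and a normal map $(X,\partial X)\to(W,\partial W)$. By (P3), it is normally bordant to the identity as a map of pairs.

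Let $\Omega\to\partial W$ be the boundary part of this bordism. It is a cobordism from $\partial X$ to $\partial W$. By (S1), applied over each component, we may assume that $\Omega\to\partial W$ is $n$-connected. Put $X'=X\cup\Omega$. Then $X'\to W$ is normally bordant to the identity rel boundary. It is also $n$-connected, because it is the composite of the $n$-connected maps
\[
X\cup_{\partial X}\Omega\longrightarrow X\cup_{\partial X}\partial W\longrightarrow W.
\]
By (S2), there are $r_0,r_1$ with
\begin{equation}\label{eq:stable}
X'\#\,r_0\Sn\cong W\#\,r_1\Sn.
\end{equation}

For $i\geq0$ let $\Omega_i=\Omega\#\,i\Sn$. It has an $n$-connected retraction to $\partial W$, so the pair $(\Omega_i,\partial W)$ is $(n-1)$-connected. By (S3), $\Omega_i$ is built on $\partial X$ from handles of index at most $n$. Its stable almost complex structure extends that of the contact manifold $\partial X$, and over handles of these indices it reduces to an almost complex structure. By Eliashberg's existence theorem \cite[Theorem 13.1]{CE12}, such a cobordism of dimension at least $6$ has a Weinstein structure with the given negative end. So
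\[
X\cup\Omega_i=X'\#\,i\Sn
\]
is a Liouville domain for every $i$. By \eqref{eq:stable}, so is $W\#\,r\Sn$ for every $r\geq r_1$.
\end{proof}

\end{document}
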